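\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=32mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\PSL}{PSL}

\numberwithin{equation}{section}

\begin{document}

\title[Modular group algebras]{Modular group algebras determine $p$-solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20C20; Secondary 20C05, 20D10}


\keywords{Modular group algebras; $p$-solvable groups; Fong's dimension formula; principal blocks}

\begin{abstract}
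We prove that, for every prime $p$, the group algebra of a finite group $G$ over a field of characteristic $p$ determines whether $G$ is $p$-solvable. In characteristic $2$ it therefore determines whether $G$ is solvable. The Cartan matrix and the Brauer character degrees of the principal block already suffice. These results follow from a converse to Fong's dimension formula.
\end{abstract}

\maketitle

\section{Introduction}

All groups in this paper are finite, $p$ is a prime, and $F$ is an algebraically closed field of characteristic $p$. Modules are finite-dimensional. We denote the projective cover of an $FG$-module $M$ by $P_G(M)$, and the trivial module by $F$. The $p$-part and the $p'$-part of a positive integer $n$ are $n_p$ and $n_{p'}$.

Brauer's Problem 2 in \cite{Brauer} asks when two groups have isomorphic group algebras. We consider the modular form of this problem: which properties of $G$ can be recovered from the algebra $FG$? The isomorphism type cannot, even when $G$ is a $2$-group and $p=2$ (see \cite{GMR}). On the other hand, $FG$ shows whether $G$ has a normal Sylow $p$-subgroup, since by Michler's theorem \cite{Michler} this happens exactly when all simple $FG$-modules have dimension prime to $p$. Navarro and Sambale \cite{NS} studied the problem for $p$-solvable groups, and proved that for these groups $FG$ determines whether the Sylow $p$-subgroups are abelian. To our knowledge, it has remained open whether $FG$ determines $p$-solvability itself. We show here that it does.

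The dimensions of the simple modules are not enough for this purpose. For $p=2$, they are $1,2,2,4$ for both $\Alt(5)$ and $\Sym(3)\times\Sym(3)$. (For the set of ordinary character degrees, see \cite{NavarroDeg}.) The Cartan matrix is not enough either. For $p=3$, the groups $\Alt(5)$ and $\Sym(4)$ have the same Cartan matrix. We use a quantity that involves both. For a simple $FG$-module $M$, put
\[
f_G(M)=\frac{\dim P_G(M)}{|G|_p\,(\dim M)_{p'}}.
\]
Fong's dimension formula (\cite{Fong}; see \cite[Corollary 10.14]{Navarro}) states that if $G$ is $p$-solvable, then $f_G(M)=1$ for all $M$.

The closest earlier work in the opposite direction is that of Malle and Weigel \cite{MW}. They classified the simple groups with $f_G(F)=1$, and deduced that a group satisfying this equation for \emph{all} primes is solvable. For a single prime, the equation does not imply $p$-solvability. Indeed, it holds whenever $G$ has a Hall $p'$-subgroup, as $\Alt(p)$ does. Our first result is a converse to Fong's formula for a single prime.

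\begin{thmA}
The following are equivalent for a finite group $G$ and a prime $p$.
\begin{enumerate}
\item[(i)] $G$ is $p$-solvable.
\item[(ii)] $f_G(M)=1$ for every simple module $M$ in the principal block of $FG$.
\item[(iii)] $f_G(F)=1$, and $f_G(M)\ge 1$ for every simple $FG$-module $M$ such that $H^1(G,M)\neq 0$.
\end{enumerate}
\end{thmA}

Neither half of (iii) can be dropped, and neither one-sided version of Fong's formula characterizes $p$-solvability. For $p=2$, the values of $f_G$ are $3,2,2,1$ when $G=\Alt(5)$, and they are $1,\frac23,\frac23,1$ when $G=\PSL_2(7)$. In both lists the trivial module comes first.

Theorem A leads to a recognition theorem for principal blocks.

\begin{thmB}
Let $G$ be a finite group and let $b$ be a $p$-block of a finite $p$-solvable group. Suppose that some bijection between the simple modules in the principal $p$-block of $G$ and those in $b$ preserves dimensions and Cartan invariants. Then $G$ is $p$-solvable.
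\end{thmB}

In particular, the isomorphism type of the principal block as an $F$-algebra determines $p$-solvability. This answers the question above, over any reasonable coefficient ring.

\begin{thmC}
Let $R$ be a commutative ring in which the prime $p$ is not a unit, and let $G$ and $H$ be finite groups with $RG\cong RH$ as $R$-algebras. Then $G$ is $p$-solvable if and only if $H$ is $p$-solvable. If $p=2$, then $G$ is solvable if and only if $H$ is solvable.
\end{thmC}

For odd primes we also prove a stable version of the converse: a group that satisfies Fong's formula up to a bounded factor has boundedly many composition factors that are not $p$-solvable.

\begin{thmD}
Let $p$ be odd, let $G$ be a finite group, and let $\gamma\ge 1$. If
\[
\gamma^{-1}\le f_G(M)\le\gamma
\]
for every simple $FG$-module $M$, then at most $5\log_2\gamma$ composition factors of $G$, counted with multiplicity, fail to be $p$-solvable.
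\end{thmD}

The logarithmic order of this bound is best possible, as one sees from the direct powers of a fixed nonabelian simple group of order divisible by $p$. All four theorems depend on the classification of the finite simple groups, through \cite{MW}.

Section~\ref{sec:covers} contains the proofs of Theorems A and D. In Section~\ref{sec:algebras} we deduce Theorems B and C.

\section{Dimensions of projective covers}\label{sec:covers}

We abbreviate $f_G(F)$ to $c(G)$. This is a positive integer, because a projective module is free over a Sylow $p$-subgroup.

Our first lemma describes how $f_G$ behaves with respect to normal subgroups. It is an application of standard Clifford theory, and the case $V=F$ of part (a) goes back to Willems \cite{Willems}. We include a proof.

\begin{lemma}\label{lem:clifford}
Let $N\unlhd G$.
\begin{enumerate}
\item[(a)] Let $V$ be an $FG$-module whose restriction $V_N$ is simple, and let $W$ be a simple $F[G/N]$-module. Then $V\otimes W$ is simple and
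\[
f_G(V\otimes W)=f_N(V_N)\,f_{G/N}(W).
\]
In particular, $f_G(W)=c(N)f_{G/N}(W)$ and $c(G)=c(N)c(G/N)$.
\item[(b)] Suppose that $G/N$ is $p$-solvable. If $M$ is a simple $FG$-module and $U$ is a simple submodule of $M_N$, then $f_G(M)=f_N(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an observation valid for every normal subgroup $N$. Let $M$ be a simple $FG$-module and $U$ a simple submodule of $M_N$. Write $P=P_G(M)$, and let $J$ be the Jacobson radical of $FN$. Then $JP$ is an $FG$-submodule of $P$, and $JM=0$ by Clifford's theorem. Hence $\overline P=P/JP$ has simple head $M$, and so it is indecomposable.

The restriction of $\overline P$ to $N$ is semisimple. The sum of its homogeneous components over any one $G$-orbit of simple $FN$-modules is a direct summand of the $FG$-module $\overline P$. So every simple summand of $\overline P_N$ is $G$-conjugate to $U$. The restriction of $P$ to $N$ is projective with head $\overline P_N$. Since conjugation preserves the dimensions of simple modules and of their projective covers, we obtain
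\begin{equation}\label{eq:cover}
\dim P_G(M)=\frac{\dim P_N(U)}{\dim U}\cdot\dim\overline P.
\end{equation}

(a) Put $U=V_N$. Let $\mathcal C$ be the category of $FG$-modules whose restriction to $N$ is a direct sum of copies of $U$. By Schur's lemma, $Y\mapsto V\otimes Y$ is an exact equivalence from the category of $F[G/N]$-modules to $\mathcal C$, with inverse $\Hom_{FN}(V,-)$. As $\mathcal C$ is closed under taking submodules, $M=V\otimes W$ is simple.

For this $M$, the module $\overline P$ lies in $\mathcal C$, and every homomorphism from $P$ to an object of $\mathcal C$ factors through $\overline P$. Thus $\overline P$ is an indecomposable projective object of $\mathcal C$ with quotient $V\otimes W$. It follows that $\overline P\cong V\otimes P_{G/N}(W)$. Now \eqref{eq:cover} gives
\[
\dim P_G(V\otimes W)=\dim P_N(U)\cdot\dim P_{G/N}(W),
\]
which is the required formula. The last two assertions are the cases $V=F$ and $V=W=F$.

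(b) Conjugate $FN$-modules have the same value of $f_N$. By induction on $|G:N|$, we may therefore assume that $G/N$ is a $p$-group or a $p'$-group.

Let $G/N$ be a $p$-group. By Green's theorem \cite[Theorem 8.11]{Navarro}, $M$ is the only simple $FG$-module lying over $U$, and $M_N$ is the direct sum of the distinct conjugates of $U$. Hence $(\dim M)_{p'}=(\dim U)_{p'}$. By Frobenius reciprocity, the projective module induced from $P_N(U)$ has head $M$. So $\dim P_G(M)=|G:N|\dim P_N(U)$, and $f_G(M)=f_N(U)$.

Let $G/N$ be a $p'$-group. Averaging over $G/N$ shows that an $FG$-module is semisimple if its restriction to $N$ is. Thus $\overline P=M$, and \eqref{eq:cover} becomes $\dim P_G(M)=e\dim P_N(U)$, where $e=\dim M/\dim U$. Since $G/N$ is a $p'$-group, $e$ divides $|G:N|$ by \cite[Theorem 8.30]{Navarro}. So $e$ is prime to $p$, and again $f_G(M)=f_N(U)$.
\end{proof}

\begin{lemma}\label{lem:MW}
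Let $S$ be a nonabelian simple group of order divisible by $p$. If $c(S)=1$, then one of the following holds:
\begin{enumerate}
\item[(i)] $S\cong\Alt(p)$ with $p\ge5$;
\item[(ii)] $S\cong\PSL_n(q)$, where $(q^n-1)/(q-1)$ is a power of $p$;
\item[(iii)] $S\cong\mathrm M_{11}$ with $p=11$, or $S\cong\mathrm M_{23}$ with $p=23$;
\item[(iv)] $S\cong\PSL_2(p)$ with $p\ge5$.
\end{enumerate}
\end{lemma}

\begin{proof}
See \cite[Theorem A]{MW}.
\end{proof}

Let $S$ act on a set $\Omega$ whose size is divisible by $p$. Let $z\in F\Omega$ be the sum of the points, and let $(F\Omega)_0$ be the submodule of vectors with coefficient sum zero. The \emph{heart} of the permutation module $F\Omega$ is $(F\Omega)_0/Fz$.

\begin{lemma}\label{lem:heart}
Suppose that $p$ is odd and that $S$ is as in {\rm(i)}, {\rm(ii)} or {\rm(iii)} of Lemma~\ref{lem:MW}. Let $\Omega$ be the natural $S$-set, of size $p$ in {\rm(i)} and {\rm(iii)}, and consisting of the projective points in {\rm(ii)}. Then the heart of $F\Omega$ is simple.
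\end{lemma}

\begin{proof}
This is contained in Mortimer's description of the hearts of the doubly transitive groups \cite[Table 1]{Mortimer}. Note that in (ii) the prime $p$ does not divide $q$, and $q$ is even if $n=2$.
\end{proof}

We next show that a simple group which satisfies Fong's formula at the trivial module violates it at a module with nonzero first cohomology.

\begin{theorem}\label{th:simple}
Let $S$ be a nonabelian simple group of order divisible by $p$, with $c(S)=1$. Then there is a simple $FS$-module $U$ such that
\[
H^1(S,U)\neq0\qquad\text{and}\qquad f_S(U)\le\tfrac23.
\]
If $p$ is odd, then $U$ can be chosen to extend to $\Aut(S)$.
\end{theorem}

\begin{proof}
The group $S$ appears in Lemma~\ref{lem:MW}. We proceed in steps.

\medskip
(1) \emph{Suppose that $S=\PSL_n(q)$ is as in Lemma~\ref{lem:MW}(ii), with $n\ge3$. Then $p$ is odd, the stabilizer of a projective point is a $p'$-group, and $\Out(S)$ is cyclic.}

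Put $m=(q^n-1)/(q-1)$. We have $(n,q)\ne(6,2)$, as $63$ is not a prime power. By Zsigmondy's theorem, some prime divides $q^n-1$ but divides no $q^i-1$ with $1\le i<n$. This prime divides $m$, so it is $p$. Thus $p$ is odd. The order of a point stabilizer divides $q^{n(n-1)/2}\prod_{i=1}^{n-1}(q^i-1)$, and hence is prime to $p$.

Since $m\equiv n\pmod{q-1}$, we have $\gcd(n,q-1)=\gcd(m,q-1)=1$. Moreover $n$ is odd, for otherwise $q+1$ would divide $m$ and $p$ would divide $q^2-1$. If $q=s^2$ for an integer $s>1$, then
\[
m=\frac{s^n-1}{s-1}\cdot\frac{s^n+1}{s+1},
\]
where both factors are integers greater than $1$. Then $p$ divides both $s^n-1$ and $s^n+1$, which is impossible. So $q=r^a$ with $r$ prime and $a$ odd, and $\Out(S)\cong C_a\times C_2$ is cyclic.

\medskip
(2) \emph{The first assertion holds if $p$ is odd and $S$ is as in (i), (ii) or (iii) of Lemma~\ref{lem:MW}.}

Let $\Omega$ be as in Lemma~\ref{lem:heart}, and put $X=F\Omega$ and $m=|\Omega|$. Then $m$ is a power of $p$ and $m\ge5$. A point stabilizer is a $p'$-group. This is clear in (i) and (iii), and in (ii) it follows from (1) when $n\ge3$, and from $p\nmid q(q-1)$ when $n=2$. Hence $m=|S|_p$, the module $X$ is projective, and a Sylow $p$-subgroup of $S$ acts regularly on $\Omega$. In particular $X$ has a unique maximal submodule, and $X\cong P_S(F)$.

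Let $U$ be the heart of $X$. By Lemma~\ref{lem:heart} it is simple, and its dimension $m-2$ is prime to $p$. The module $X/Fz$ has a unique maximal submodule, so the sequence
\[
0\longrightarrow U\longrightarrow X/Fz\longrightarrow F\longrightarrow0
\]
does not split. Thus $H^1(S,U)=\Ext^1_{FS}(F,U)\ne0$.

Since $p$ is odd, $\Lambda^2X$ is a direct summand of $X\otimes X$, so it is projective and hence injective. The map $x\mapsto z\wedge x$ is an $FS$-homomorphism from $X$ to $\Lambda^2X$ with kernel $Fz$. It therefore embeds $U$ in $\Lambda^2X$. As $P_S(U)$ is the injective hull of $U$, we get $\dim P_S(U)\le m(m-1)/2$. Consequently
\[
f_S(U)\le\frac{m-1}{2(m-2)}\le\frac23.
\]

\medskip
(3) \emph{The first assertion holds if $S=\PSL_2(p)$ with $p\ge5$.}

By \cite[Section 7]{Alperin}, $P_S(F)$ is uniserial with composition factors $F,U,F$, where $\dim U=p-2$, and $\dim P_S(U)=2p$. So $H^1(S,U)\ne0$ and $f_S(U)=2/(p-2)\le2/3$.

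\medskip
(4) \emph{The modules found in (2) and (3) extend to $\Aut(S)$.}

In both steps, $U$ is the only nontrivial composition factor of $P_S(F)$. Its isomorphism class is therefore invariant under $\Aut(S)$. The group $\Out(S)$ has order at most $2$ in cases (i), (iii) and (iv). In case (ii) it is cyclic, by (1) if $n\ge3$, and because $q$ is even if $n=2$. An invariant simple module extends across a cyclic quotient \cite[Theorem 8.12]{Navarro}, which proves the claim.

\medskip
(5) \emph{The theorem holds for $p=2$.}

By Lemma~\ref{lem:MW} and (1), $S=\PSL_2(q)$, where $q\ge7$ and $q+1=|S|_2$. We use the decomposition numbers in \cite{Burkhardt}. The principal block has three irreducible Brauer characters $1,\varphi_1,\varphi_2$, where $\varphi_1$ and $\varphi_2$ have the odd degree $(q-1)/2$. Its nontrivial ordinary irreducible characters are:
\begin{itemize}
\item two characters of degree $(q-1)/2$, which reduce to $\varphi_1$ and $\varphi_2$;
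\item the Steinberg character, which reduces to $1+\varphi_1+\varphi_2$;
\item $(q-3)/4$ characters of degree $q-1$, each reducing to $\varphi_1+\varphi_2$.
\end{itemize}
Since $F$ is not projective, some simple module $U$ in the principal block satisfies $H^1(S,U)\ne0$. As $S$ is perfect, $U$ is nontrivial, so it affords $\varphi_1$ or $\varphi_2$. In either case
\[
\dim P_S(U)=\frac{q-1}{2}+q+\frac{(q-3)(q-1)}{4}=\frac{(q+1)^2}{4}.
\]
Hence $f_S(U)=(q+1)/(2(q-1))\le2/3$.
\end{proof}

The following is Theorem A.

\begin{theorem}\label{th:A}
The following are equivalent for a finite group $G$.
\begin{enumerate}
\item[(i)] $G$ is $p$-solvable.
\item[(ii)] $f_G(M)=1$ for every simple module $M$ in the principal block of $FG$.
\item[(iii)] $c(G)=1$, and $f_G(M)\ge1$ for every simple $FG$-module $M$ such that $H^1(G,M)\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
That (i) implies (ii) is Fong's formula, which is also the case $N=1$ of Lemma~\ref{lem:clifford}(b). A simple module with nonzero first cohomology lies in the principal block, so (ii) implies (iii).

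Assume (iii), and suppose that $G$ is not $p$-solvable. Let $L$ be the smallest normal subgroup of $G$ with $p$-solvable quotient. Then $L\ne1$ and $L=\mathbf O^p(L)=\mathbf O^{p'}(L)$. If $K$ is a maximal normal subgroup of $L$, then $S=L/K$ is therefore a nonabelian simple group of order divisible by $p$. Two applications of Lemma~\ref{lem:clifford}(a) give
\[
1=c(G)=c(G/L)\,c(S)\,c(K).
\]
The three factors are positive integers, so $c(S)=c(K)=1$.

Let $U$ be the module provided by Theorem~\ref{th:simple}, and view it as an $FL$-module. Lemma~\ref{lem:clifford}(a) yields
\[
f_L(U)=c(K)f_S(U)\le\tfrac23.
\]
Inflation is injective on first cohomology, so $H^1(L,U)\ne0$. By Shapiro's lemma, the induced module $U^G$ satisfies $H^1(G,U^G)\ne0$. The long exact cohomology sequence shows that $H^1(G,M)\ne0$ for some composition factor $M$ of $U^G$.

The restriction of $U^G$ to $L$ is a direct sum of conjugates of $U$. So by Clifford's theorem, $U$ is isomorphic to a submodule of $M_L$. Since $G/L$ is $p$-solvable, Lemma~\ref{lem:clifford}(b) gives $f_G(M)=f_L(U)<1$. This contradicts (iii).
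\end{proof}

We turn to Theorem D.

\begin{theorem}\label{th:D}
Let $p$ be odd and let $\gamma\ge1$. Suppose that $\gamma^{-1}\le f_G(M)\le\gamma$ for every simple $FG$-module $M$. Then at most $5\log_2\gamma$ composition factors of $G$, counted with multiplicity, fail to be $p$-solvable.
\end{theorem}

\begin{proof}
Among the composition factors $S$ of $G$ that are not $p$-solvable, let $a(G)$ be the number with $c(S)=1$, and let $a'(G)$ be the number with $c(S)\ge2$. By Lemma~\ref{lem:clifford}(a),
\begin{equation}\label{eq:large}
2^{a'(G)}\le c(G)\le\gamma.
\end{equation}
We claim that every finite group $G$ has a simple module $M$ with
\begin{equation}\label{eq:small}
f_G(M)\le\left(\tfrac23\right)^{a(G)}c(G).
\end{equation}
We use induction on $|G|$, the case $G=1$ being clear. Let $N$ be a minimal normal subgroup of $G$, and let $W$ be a simple module satisfying \eqref{eq:small} for $G/N$. If $a(N)=0$, then $M=W$ satisfies \eqref{eq:small} for $G$, by Lemma~\ref{lem:clifford}(a).

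Otherwise $N\cong S^t$, where $t=a(N)$ and $S$ is as in Theorem~\ref{th:simple}. Then $c(N)=1$. Let $U$ be the module from that theorem, and let $\widehat U$ be an extension of $U$ to $\Aut(S)$. The group $\Aut(N)\cong\Aut(S)\wr\Sym(t)$ acts on $V=\widehat U^{\otimes t}$, with $\Sym(t)$ permuting the tensor factors. Through the conjugation action of $G$ on $N$, the space $V$ becomes an $FG$-module. Its restriction to $N$ is the outer tensor product of $t$ copies of $U$. This module is simple, and its projective cover is the outer tensor product of $t$ copies of $P_S(U)$. By Lemma~\ref{lem:clifford}(a), $M=V\otimes W$ is simple and
\[
f_G(M)=f_S(U)^t f_{G/N}(W)\le\left(\tfrac23\right)^{t+a(G/N)}c(G/N)=\left(\tfrac23\right)^{a(G)}c(G).
\]
This proves the claim.

Under the hypothesis of the theorem, \eqref{eq:small} gives $(3/2)^{a(G)}\le\gamma^2$. Since $(3/2)^2>2$, we get $a(G)\le4\log_2\gamma$. Together with \eqref{eq:large}, this yields $a(G)+a'(G)\le5\log_2\gamma$.
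\end{proof}

\section{Blocks and group algebras}\label{sec:algebras}

To apply Theorem~\ref{th:A} to a single block, we must recover the order of a Sylow $p$-subgroup from that block.

\begin{lemma}\label{lem:sylow}
Let $b$ be a block of $FH$ containing a module of dimension $1$. Then $|H|_p$ is the largest elementary divisor of the Cartan matrix of $b$.
\end{lemma}

\begin{proof}
Let $D$ be a defect group of $b$. The integer $|H|_p/|D|$ divides the dimension of every simple module in $b$ by \cite[Corollary 3.17]{Navarro}, so $|D|=|H|_p$. The largest elementary divisor of the Cartan matrix of $b$ is $|D|$ by \cite[Theorem 3.26]{Navarro}.
\end{proof}

We can now prove Theorem B.

\begin{theorem}\label{th:B}
Let $B_0$ be the principal block of $FG$, and let $b$ be a block of $FH$, where $H$ is $p$-solvable. Suppose that $M\mapsto M'$ is a bijection from the simple modules in $B_0$ to those in $b$ which preserves dimensions and Cartan invariants. Then $G$ is $p$-solvable.
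\end{theorem}

\begin{proof}
Both blocks contain a module of dimension $1$, so $|G|_p=|H|_p$ by Lemma~\ref{lem:sylow}. Let $(c_{MT})$ be the Cartan matrix of $B_0$. For a simple module $M$ in $B_0$, we have
\[
\dim P_G(M)=\sum_T c_{MT}\dim T=\sum_T c_{MT}\dim T'=\dim P_H(M'),
\]
where $T$ runs over the simple modules in $B_0$. By Fong's formula for $H$, the right-hand side is $|H|_p(\dim M')_{p'}=|G|_p(\dim M)_{p'}$. Thus $f_G(M)=1$ for every such $M$, and $G$ is $p$-solvable by Theorem~\ref{th:A}.
\end{proof}

We conclude with Theorem C.

\begin{theorem}\label{th:C}
Let $R$ be a commutative ring in which $p$ is not a unit, and suppose that $RG\cong RH$ as $R$-algebras. Then $G$ is $p$-solvable if and only if $H$ is $p$-solvable. If $p=2$, then $G$ is solvable if and only if $H$ is solvable.
\end{theorem}

\begin{proof}
Choose a maximal ideal $\mathfrak m$ of $R$ containing $p$, and take $F$ to be an algebraic closure of $R/\mathfrak m$. Extension of scalars gives an isomorphism $FG\cong FH$ of $F$-algebras. It maps the principal block of $FG$ onto some block of $FH$, and it preserves dimensions of simple modules and Cartan invariants. If $H$ is $p$-solvable, then so is $G$, by Theorem~\ref{th:B}. The converse follows by symmetry. The last assertion holds because a $2$-solvable group is solvable, by the Odd Order Theorem \cite{FT}.
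\end{proof}

\end{document}
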